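\documentclass[12pt]{article}
\usepackage{amssymb, amsmath, amsthm}

\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\A}{{\bf A}}
\newcommand{\PP}{{\bf P}}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\OO}{\mc{O}}
\newcommand{\X}{\mf{X}}
\newcommand{\h}{\mf{h}}
\newcommand{\m}{\mf{m}}
\newcommand{\p}{\mf{p}}
\newcommand{\q}{\mf{q}}
\newcommand{\el}{\mf{l}}
\newcommand{\G}{\mc{G}}
\newcommand{\R}{\mc{R}}
\newcommand{\bx}{{\bf x}}
\newcommand{\bw}{{\bf w}}
\newcommand{\bt}{{\bf t}}

\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel} \DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\GL}{GL} \DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Pic}{Pic} \DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym} \DeclareMathOperator{\Ind}{Ind}
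\DeclareMathOperator{\AJ}{AJ} \DeclareMathOperator{\loc}{loc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cup products of units and the Eisenstein ideal over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F \neq \Q$ be a totally real field. We study the cup product pairing on units in the anticyclotomic tower of a CM extension of $F$, with values in an odd eigenspace of a class group modulo $p$. Under mild conditions on the character, and with no assumption on any class group, we prove that the pairing is surjective in all high layers. This is the analogue over $F$ of a conjecture of W.\ McCallum and R.\ Sharifi. If $F$ has even degree, we prove more: the composition of the pairing with any nonzero functional is perfect, up to a kernel of lower order of growth. The proof uses no explicit units. We show that every unramified extension of the two relevant characters is a quotient of the cohomology of a Shimura curve modulo the Eisenstein ideal, by patching at Taylor--Wiles primes chosen to make certain cup products generic. CM points on the curve then bound the kernel of the pairing.
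\end{abstract}

\section{Introduction}

Let $p$ be an odd prime and $K$ a number field containing $\mu_p$. For a finite set $S$ of primes containing those above $p$, write $G_{K,S}$ for the Galois group of the maximal extension of $K$ unramified outside $S$ and the infinite places. Two $S$-units of $K$ have a cup product in $H^2(G_{K,S},\mu_p^{\otimes 2})$, a group that agrees with the twisted class group $\mathrm{Cl}_K \otimes \mu_p$ up to local terms. One would like to know how much of the class group is reached in this way, and how far the pairing is from being perfect.

For $K = \Q(\mu_p)$, McCallum and Sharifi \cite{mcs} conjectured that the cup products generate the minus part. Sharifi \cite{sh-eis} verified this for $p < 1000$ by relating one cup product to the Eisenstein ideal. He also expressed the expectations that the pairing is surjective as a map and that it is only mildly degenerate. This work grew into his conjectures on modular symbols \cite{sh-rec}, towards which there are results of T.\ Fukaya and K.\ Kato \cite{fk} and M.\ Ohta \cite{ohta}; see \cite{sh-lens} for a recent survey. The link with cup products in that theory, and in its counterpart for imaginary quadratic fields \cite{lssw}, comes from explicit units and the relations among their Steinberg symbols. Over a general totally real field, no such units are known. S.-C.\ Shih \cite{shih} has computed Eisenstein congruence modules in that setting as a first step, but we know of no general nonvanishing result for the pairing.

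In this paper, we establish both surjectivity and near-perfectness over totally real fields, in anticyclotomic towers. Let $F$ be totally real of degree $d \ge 2$, and let $\omega$ be the Teichm\"uller character of $G_F$. Let $\psi$ be a totally odd character of $G_F$ of finite order prime to $p$, and put $\theta = \psi\omega$. Our characters take values in the integer ring $\OO$ of a finite unramified extension of $\qp$, with residue field $k$. From now on, $S$ consists of the primes of $F$ that divide $p$ or at which $\psi$ ramifies.

\begin{hypothesis} \label{hyp1} We assume the following.
\begin{enumerate}
\item[a.] $[F(\mu_p):F] > 2$.
\item[b.] $\psi^2 \neq 1$, and $\psi$ is not a power of $\omega$.
\item[c.] For each $v \mid p$, the restriction of $\psi$ to a decomposition group $G_v$ is neither $1$ nor $\omega^{-1}$.
\end{enumerate}
\end{hypothesis}

Let $L$ be the extension of $F(\mu_p)$ cut out by $\psi$, and let $A$ be the $\psi$-eigenspace of $\mathrm{Cl}_L \otimes k$. This is the class group that we wish to reach. Fix a prime $\p \mid p$ of $F$, a totally imaginary quadratic extension $E$ of $F$, and a character $\nu$ of $G_E$ of finite order prime to $p$. Let $\nu'$ be the conjugate of $\nu$ over $F$.

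\begin{hypothesis} \label{hyp2} We assume the following.
\begin{enumerate}
\item[a.] Every prime in $S - \{\p\}$ splits in $E$.
\item[b.] The character $\nu$ is unramified outside $S$, and at one of the two primes above each prime in $S - \{\p\}$.
\item[c.] The restriction of $\nu$ to the ideles of $F$ is $\theta$, and $\nu \neq \nu'$.
\end{enumerate}
\end{hypothesis}

Such pairs $(E,\nu)$ exist for every $\psi$ (see Section \ref{prelim}). Let $f = [F_{\p}:\qp]$, and let $E_{\infty}$ be the $\zp^f$-extension of $E$ contained in the ring class field of conductor $\p^{\infty}$. Put $\Gamma = \Gal(E_{\infty}/E)$, and let $E_n$ be the fixed field of $\Gamma^{p^n}$. Let $K$ be the extension of $EL$ cut out by $\nu$, put $K_n = KE_n$, and let $\mc{E}_n$ be the unit group of $K_n$. Cup product, followed by corestriction to $L$ and projection to the $\theta$-eigenspace, defines a pairing
$$
(\,\cdot\,,\,\cdot\,)_n \colon (\mc{E}_n \otimes k)^{(\nu)} \times (\mc{E}_n \otimes k)^{(\nu')} \to A \otimes \mu_p.
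$$
The eigenspaces on the left are taken for $\Gal(K_n/E_n)$. Each has dimension $dp^{nf}$, by the unit theorem.

\begin{theorem} \label{main}
For every nonzero linear functional $y$ on $A \otimes \mu_p$, the rank of the bilinear form $y \circ (\,\cdot\,,\,\cdot\,)_n$ is at least
$$
2\lfloor d/2 \rfloor \, p^{nf} - O(p^{n(f-1)}).
$$
In particular, if $d$ is even and $F_{\p} = \qp$, then its kernels have bounded dimension.
\end{theorem}

Let $A_{\psi}$ denote the isotypic component of $\mathrm{Cl}_L/p$ that belongs to $\psi$, so that $A_{\psi} \otimes k$ is the sum of the conjugates of $A$.

\begin{corollary} \label{surj}
For all sufficiently large $n$, the pairing $\mc{E}_n \times \mc{E}_n \to A_{\psi} \otimes \mu_p$ is a surjective map. In fact, the proportion of those $u \in \mc{E}_n/\mc{E}_n^p$ for which pairing with $u$ is surjective tends to $1$.
\end{corollary}

Hypothesis \ref{hyp1}c and the condition $\psi^2 \neq 1$ have counterparts in \cite{sh-eis}. We need no counterpart of the assumption made there on a second Bernoulli number, and $A$ need not be cyclic. On the other hand, our method excludes the powers of $\omega$, so it says nothing about the original conjecture for $\Q(\mu_p)$. It also gives no bound on the $n$ in Corollary \ref{surj}.

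We now describe the proof. A nonzero functional $y$ determines a nonsplit extension
\begin{equation} \label{Vy}
0 \to k(\psi) \to V_y \to k \to 0
\end{equation}
of $G_F$-modules whose class is everywhere unramified. Cup product with $y$ is the connecting map of \eqref{Vy}, so the kernel in Theorem \ref{main} is controlled by a Selmer group of a twist of $V_y$. The two characters contribute Euler characteristics $d$ and $-d$ to this group. Iwasawa theory for characters cannot decide whether these contributions cancel, and we must use $V_y$ itself.

The first step is to find every $V_y$ as a quotient of the cohomology of a Shimura curve of prescribed level (Theorem \ref{realize}). For modular curves, this is a consequence of Ohta's theorem \cite{ohta} that Sharifi's map $\Upsilon$ is an isomorphism. We argue by the patching method of R.\ Taylor and A.\ Wiles \cite{tw}. In the reducible case, Taylor--Wiles primes cannot remove the off-diagonal obstructions, and the modularity theorems of \cite{sw, dt} work around them. We determine the obstructions instead. To first order, they are matrices of cup products. By prescribing Frobenius elements in Heisenberg extensions, we make the entries of these matrices independent variables. The patched ring is then an explicit determinantal ring, and we identify the patched module from its self-duality and the divisor class group. The last idea is due to J.\ Manning \cite{manning} in the irreducible case. Auxiliary primes were used to control cup products, for another purpose, by A.\ Schmidt \cite{schmidt}.

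The second step follows M.\ Bertolini and H.\ Darmon \cite{bd}, whose construction was carried over to totally real fields in \cite{nekovar}. CM points on a Shimura curve ramified at a prime $\el$ give cohomology classes with values in $V_y$. Their residues at $\el$ are toric periods of a mod $p$ Eisenstein eigenform on a definite quaternion algebra. These periods are nonzero by the method of V.\ Vatsal \cite{vatsal} and the equidistribution theorem of C.\ Cornut and Vatsal \cite{cv}, and global reciprocity then bounds the Selmer group.

Section \ref{prelim} introduces the Galois cohomology groups and Hecke modules that we use. The first step occupies Sections \ref{galrep} and \ref{aux}, and the second occupies Sections \ref{cm} and \ref{selmer}. The commutative algebra is in Appendix \ref{ring}.

\section{Preliminaries} \label{prelim}

We identify Galois and idele class characters by sending a uniformizer $\varpi_v$ to a geometric Frobenius element $\Phi_v$. We write $\A_F$ and $\A_E$ for the rings of finite adeles. Let $\epsilon$ be the cyclotomic character, and put $\Psi = \theta\epsilon^{-1}$, which is congruent to $\psi$. We suppose that $r = \dim_k A$ is positive, as there is otherwise nothing to prove.

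\begin{remark}
To satisfy Hypothesis \ref{hyp2}, take any $E$ that is split at $S$, is ramified at some odd prime, and has no roots of unity but $\pm 1$. Then $E^{\times} \cap \A_F^{\times}\hat{\OO}_E^{\times} = F^{\times}$. Define $\nu$ to be $\theta$ on $\A_F^{\times}$, and to be $(1,\theta_v)$ on the units above $v \in S - \{\p\}$. On the units above $\p$, take $(\xi^{-1},\xi\theta_{\p})$ for a tame character $\xi$ with $\xi^2\theta_{\p}$ ramified. On the remaining units, take the trivial character. Now extend to $\A_E^{\times}/E^{\times}$ and pass to the prime-to-$p$ part.
\end{remark}

We use two kinds of auxiliary primes, both outside $S$. A \emph{Kolyvagin prime} is a prime $\el$ that is inert in $E$ and satisfies $\omega(\Phi_{\el}) = \psi(\Phi_{\el}) = -1$. A \emph{Taylor--Wiles prime} is a prime $\q$ with $\omega(\Phi_{\q}) = 1$ and $\psi(\Phi_{\q}) \neq 1$. Let $\Sigma$ be a set of at most two Kolyvagin primes such that
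$$
e = d + |\Sigma|
$$
is odd; thus $e \ge 3$. Let $Q$ be a finite set of Taylor--Wiles primes, and put $\G = G_{F,S \cup \Sigma \cup Q}$. For $v \in S \cup \Sigma \cup Q$, the character $\psi$ is nontrivial on $G_v$, and $\theta$ is trivial on $G_v$ exactly when $v \in \Sigma$.

Compactly supported cohomology $H^i_c(\G,\,\cdot\,)$ is computed by pairs $(x,(m_v))$, where $x$ is an $i$-cochain on $\G$ and $m_v$ is an $(i-1)$-cochain on $G_v$ for $v \in S \cup \Sigma \cup Q$. The differential sends this pair to $(dx,(x|_{G_v} - dm_v))$. By Poitou--Tate duality, $H^i_c(\G,k(\chi))$ is dual to $H^{3-i}(\G,k(\omega\chi^{-1}))$. We write $\Sha^i$ for the kernel of restriction to these $G_v$.

\begin{lemma} \label{dims}
The spaces
$$
H^1_c(\G,k(\psi)), \quad H^1(\G,k(\omega\psi^{-1})), \quad \Sha^1(\G,k(\theta)), \quad H^1(\G,k(\psi^{-1}))
$$
are independent of $Q$. The first is $\Hom_k(A,k)$. Their dimensions are $r$, $r$, $r'$ and $r'+e$, for some $r' \ge 0$.
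\end{lemma}

\begin{proof}
The four characters have no cohomology on $G_{\q}$ for $\q \in Q$, which gives the independence. If $\psi$ is nontrivial on $G_v$, then an unramified class in $H^1(G_v,k(\psi))$ is zero. So the first space consists of the everywhere unramified classes, and is $\Hom_k(A,k)$. It is dual to $H^2(\G,k(\omega\psi^{-1}))$, and the nontrivial even character $\omega\psi^{-1}$ has Euler characteristic zero. This gives the second dimension. Finally, there is an exact sequence
\begin{equation} \label{h2seq}
0 \to \Sha^2(\G,k(\psi^{-1})) \to H^2(\G,k(\psi^{-1})) \to \bigoplus_{\el \in \Sigma} H^2(G_{\el},k(1)) \to 0,
\end{equation}
whose first term is dual to $\Sha^1(\G,k(\theta))$. As $\psi$ is totally odd, the Euler characteristic formula gives the last dimension.
\end{proof}

In particular, a nonzero $y \in \Hom_k(A,k)$ defines an extension \eqref{Vy}. It splits on $G_v$ for $v \in S$ and for every Kolyvagin prime $v$, with complementary line $V_y^{G_v}$.

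Let $D$ be the quaternion algebra over $F$ ramified at $\Sigma$ and at all real places but one, and put $\hat{D} = D \otimes_F \A_F$. Define a compact open subgroup $U = \prod_v U^{(v)}$ of $\hat{D}^{\times}$ as follows. For $v \in S \cup Q$, let $n_v$ be the larger of $1$ and the conductor exponent of $\theta_v$, and let $U^{(v)} \subset \GL_2(\OO_v)$ consist of the matrices that are upper triangular modulo $v^{n_v}$. Elsewhere, take the unit group of a maximal order. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{\q \in Q} (\OO_F/\q)^{\times}$. There is a character
$$
\lambda \colon U\A_F^{\times}/F^{\times} \to \OO[\Delta_Q]^{\times}
$$
that equals $\theta$ on $\A_F^{\times}$, sends $(u_{ij}) \in U^{(v)}$ to $\theta_v(u_{22})$ for $v \in S$ and to $[u_{11}/u_{22}]$ for $v \in Q$, and is trivial on the other factors. It defines a local system on the compact orbifold
$$
Y_Q = D^{\times} \backslash (({\bf C} - {\bf R}) \times \hat{D}^{\times})/U\A_F^{\times}.
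$$
Let $X_Q$ be the Shimura curve obtained on replacing $U\A_F^{\times}$ by $\ker \lambda$. Then $H^1(Y_Q,\lambda)$ is the $\theta$-eigenspace of $H^1(X_Q,\OO)$. We use the canonical model of $X_Q$ over $F$ in which $t \in \A_E^{\times}$ acts on the points with CM by $E$ through left multiplication by $t^{-1}$. The results that we cite on the reduction of Shimura curves are often stated for small level. The curve $X_{\emptyset}$ is a quotient of such a curve by a group whose order is bounded independently of $\Sigma$. We discard the finitely many Kolyvagin primes that divide $2$ or one of these orders.

We have the usual Hecke operators $T_v$ for $v \notin S \cup \Sigma \cup Q$ and $U_v$ for $v \in S \cup Q$. For $\el \in \Sigma$, let $U_{\el}$ be the action of a uniformizer of $D_{\el}$. The Eisenstein maximal ideal $\m$ is generated by the maximal ideal of $\OO[\Delta_Q]$ and by all $T_v - 1 - \psi(\Phi_v)$ and $U_v - 1$. Put
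$$
\X_Q = H^1(Y_Q,\lambda)_{\m},
$$
and let $\h_Q$ be the $\OO[\Delta_Q]$-algebra generated by the Hecke operators on $\X_Q$.

The eigensystems in a space of $k$-valued functions of the reduced norm belong to twists of $1 \oplus \omega^{-1}$. By Hypothesis \ref{hyp1}b, therefore,
\begin{equation} \label{notnorm}
\text{no twist of $1 \oplus \psi$ occurs among functions of the reduced norm.}
\end{equation}

\begin{proposition} \label{hecke} Suppose that $\X_{\emptyset} \neq 0$.
\begin{enumerate}
\item[a.] The $\OO[\Delta_Q]$-module $\X_Q$ is free. Its coinvariants are $G_F$-isomorphic to $\X_{\emptyset}$, compatibly with a surjection $\h_Q \to \h_{\emptyset}$.
\item[b.] There is a perfect $\OO[\Delta_Q]$-valued pairing on $\X_Q$ for which $\h_Q$ is self-adjoint.
\item[c.] The ring $\h_Q$ is reduced, and $\X_Q[1/p]$ is free of rank two over $\h_Q[1/p]$. The group $\G$ acts with determinant $\Psi$, the trace of $\Phi_v$ is $T_v$, and every specialization in characteristic zero is absolutely irreducible.
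\item[d.] For $v \in S \cup \Sigma \cup Q$, there is a character $u_v \colon G_v \to 1 + \m\h_Q$ such that $\X_Q[1/p]$ has a $G_v$-stable line of character $u_v$. For $v \in S$, it is unramified with $u_v(\Phi_v) = U_v$. For $v \in \Sigma$, it is trivial and $U_v = 1$. For $v \in Q$, it sends $\varpi_v$ to $U_v$ and a unit to its class in $\Delta_Q$.
\end{enumerate}
\end{proposition}

\begin{proof}
An element of order $p$ in $D^{\times}/F^{\times}$ would force $\zeta_p + \zeta_p^{-1} \in F$. By Hypothesis \ref{hyp1}a, the isotropy groups of $Y_Q$ therefore have order prime to $p$. So $R\Gamma(Y_Q,\lambda)$ is a perfect complex whose formation commutes with change of coefficients. Modulo the maximal ideal of $\OO[\Delta_Q]$, its cohomology in degrees $0$ and $2$ vanishes at $\m$, by \eqref{notnorm}. Hence $\X_Q$ is free, and its coinvariants are the corresponding cohomology with coefficients in $\OO$.

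By the Jacquet--Langlands correspondence and \cite{carayol}, the space $\X_Q \otimes \overline{\Q}_p$ is a sum over cuspidal representations $\pi$ of parallel weight two and central character $\theta$. The summand for $\pi$ is the irreducible Galois representation of $\pi$, tensored with a product of local eigenspaces. (With our choice of model, cup product into $H^2$ shows that the determinant is $\Psi$. The opposite convention would twist the representation by $\theta^{-1}$.) Each local eigenspace is a line. At $v \in S$ prime to $p$, it is the new line, since the level is the conductor of $\theta_v$. At $v \mid p$, it is the ordinary line, and at $v \in \Sigma$ the local representation is a character. At $v \in Q$, the condition $\psi(\Phi_v) \neq 1$ makes $\pi_v$ a tame principal series whose two characters are distinct modulo $p$, and $U_v \equiv 1$ selects one of them. This proves c. Part d is local-global compatibility \cite{carayol, wiles-ord}.

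For $\q \in Q$, let $\alpha \equiv 1$ and $\beta$ be the roots in $\h_{\emptyset}$ of $X^2 - T_{\q}X + \Psi(\Phi_{\q})$. The map $U_{\q} - \beta$, followed by the trace to level prime to $\q$, is multiplication by the unit $\alpha N\q - \beta$. The product of these maps is thus a split injection of $\X_{\emptyset}$ into the coinvariants of $\X_Q$. The ranks agree by the previous paragraph, which proves a.

Finally, let $w \in \hat{D}^{\times}$ be the Atkin--Lehner element at $S \cup Q$. We have $\lambda(u)\lambda(w^{-1}uw) = \theta(\Nrd u)$. Translation by $w$ followed by multiplication by $\theta^{-1} \circ \Nrd$ therefore carries $\lambda$ to $\lambda^{-1}$, and it carries each Hecke operator to its transpose. Poincar\'e duality gives b.
\end{proof}

We also need the following well-known congruence.

\begin{theorem}[Wiles, Skinner--Wiles] \label{congruence}
There is a cuspidal Hilbert eigenform of parallel weight two, level $\prod_{v \in S} v^{n_v}$ and character $\theta$ such that, modulo a prime above $p$, we have $T_v \equiv 1 + \psi(\Phi_v)$ for $v \notin S$ and $U_v \equiv 1$ for $v \in S$.
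\end{theorem}

Indeed, $A \neq 0$ implies that $p$ divides $L(0,\psi^{-1})$ by \cite[Theorem 3]{wiles}, and hence that it divides $L_p(-1,\omega\psi^{-1})$. The ordinary Eisenstein series is then cuspidal modulo $p$, so the Eisenstein maximal ideal occurs in the ordinary cuspidal Hecke algebra; see \cite[Section 3.4]{sw}, and compare \cite[Theorem 1.2]{shih}. Hida's control theorem provides a form of weight two.

\section{The Galois representation} \label{galrep}

In this section, we suppose that $\X_{\emptyset} \neq 0$ and find relations in $\h_Q$ whose linear terms are cup products. Fix a complex conjugation $\iota$, with eigenspaces $\X_Q = \X_Q^- \oplus \X_Q^+$, and write the action of $\sigma \in \G$ as
$$
\begin{pmatrix} a(\sigma) & b(\sigma) \\ c(\sigma) & a'(\sigma) \end{pmatrix}.
$$
Taking the traces of $\sigma$ and $\iota\sigma$ shows that $a$ and $a'$ take values in $\h_Q$ and reduce to $\psi$ and $1$. Let $B \subset \Hom(\X_Q^+,\X_Q^-)$ and $C \subset \Hom(\X_Q^-,\X_Q^+)$ be the $\h_Q$-spans of the values of $b$ and $c$. An element of $B$ and an element of $C$, composed in either order, give multiplication by the same element of $\m\h_Q$. The ideal $J = BC$ has finite index in $\h_Q$, by the irreducibility in Proposition \ref{hecke}c.

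Let $H_Q$ be the Galois group of the maximal abelian $p$-extension of $F$ that is unramified outside $Q$ and totally split at $\Sigma$. Put $\Lambda_Q = \OO[H_Q]$, and let $\chi \colon \G \to \Lambda_Q^{\times}$ be the tautological character. Modulo $J$, the functions $a$ and $a'$ are characters with product $\Psi$. For $v \in S \cup \Sigma \cup Q$, comparison of traces gives $a'|_{G_v} \equiv u_v$, because $\psi$ is nontrivial on $G_v$. By Proposition \ref{hecke}d, the character $a'$ therefore induces a surjection
$$
\Lambda_Q \to \h_Q/J.
$$
We identify the cotangent space of $\Lambda_Q/p$ with $H_Q \otimes k$. The image there of an element of the maximal ideal will be called its \emph{linear term}.

Consider the space
$$
\mc{P} = \bigl(H^1_c(\G,k(\psi)) \otimes_k H^1(\G,k(\omega\psi^{-1}))\bigr) \oplus \bigl(\Sha^1(\G,k(\theta)) \otimes_k H^1(\G,k(\psi^{-1}))\bigr),
$$
which does not depend on $Q$. After lifting $\Sha^1$ to $H^1_c$, cup product gives a map
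$$
\cup_Q \colon \mc{P} \to H^2_c(\G,k(1)) \cong \G^{\mathrm{ab}} \otimes k \to H_Q \otimes k.
$$
The lift is ambiguous only at $\Sigma$, and the ambiguity disappears in $H_Q$.

\begin{lemma} \label{relations}
There are generators $b_1, \ldots, b_r$ of $B$ and $c_1, \ldots, c_{r'+e}$ of $C$, and matrices $\bx$ and $\bw$ over $\m\h_Q$ of sizes $r \times r$ and $r' \times (r'+e)$, with the following properties.
\begin{enumerate}
\item[a.] We have $\sum_j x_{ij}b_j = 0$ and $\sum_j w_{ij}c_j = 0$ for all $i$, and $\det \bx = 0$.
\item[b.] Modulo $J$, the entries of $\bx$ and $\bw$ are the images of elements of $\Lambda_Q$ whose linear terms are the images under $\cup_Q$ of a basis of $\mc{P}$.
\item[c.] We have $b(\sigma) \equiv \sum_i y_i(\sigma)b_i \bmod \m B$, for cocycles $y_i$ whose classes form a basis of $\Hom_k(A,k)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complexes $R\Gamma_c(\G,\Lambda_Q(\Psi\chi^{-2}))$ and $R\Gamma(\G,\Lambda_Q(\Psi^{-1}\chi^2))$ are perfect and commute with change of coefficients \cite[Proposition 1.6.5]{fk-form}. By Lemma \ref{dims}, their minimal models are
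$$
\Lambda_Q^r \xrightarrow{\bar{\bx}} \Lambda_Q^r \qquad \text{and} \qquad \Lambda_Q^{r'+e} \to \Lambda_Q^{r'+|\Sigma|},
$$
in degrees $1$ and $2$. For $\el \in \Sigma$, the character $\Psi^{-1}\chi^2$ equals $\epsilon$ on $G_{\el}$, so its local $H^2$ is $\Lambda_Q$. By \eqref{h2seq}, the cokernel of the second map surjects onto $\Lambda_Q^{|\Sigma|}$. That map thus takes values in a free summand of rank $r'$ lifting $\Sha^2$, and is given by an $r' \times (r'+e)$ matrix $\bar{\bw}$.

A homomorphism $z \colon H_Q \to k$ defines a map from $\Lambda_Q$ to the dual numbers. The resulting linear terms of $\bar{\bx}$ and $\bar{\bw}$ are connecting homomorphisms, and so are given by cup product with $\pm 2z$. Pairing their targets with $H^1(\G,k(\omega\psi^{-1}))$ and $\Sha^1(\G,k(\theta))$, we find that the linear terms of the entries are the images of a basis of $\mc{P}$.

Modulo $J$, the function $b/a'$ is a cocycle with values in $(B/JB)(\Psi\chi^{-2})$. For $\sigma, \tau \in G_v$ with $v \in S \cup \Sigma \cup Q$, Proposition \ref{hecke}d gives
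$$
(\sigma - u_v(\sigma))(\tau - \Psi u_v^{-1}(\tau)) = 0
$$
on $\X_Q$. The upper right entry of this identity reads
$$
(a-a')(\sigma)\,b(\tau) \equiv b(\sigma)\,(a-a')(\tau) \bmod JB.
$$
Taking $\sigma$ with $\psi(\sigma) \neq 1$, we see that $b/a'$ is a coboundary on $G_v$. It therefore defines a class in $H^1_c$, that is, a vector $(\bar{b}_j) \in (B/JB)^r$ killed by $\bar{\bx}$. A coboundary that vanishes at $\iota$ is zero, and $b(\iota) = 0$. So c holds for any lifts $b_j$, once the $y_i$ are normalized to vanish at $\iota$. By Nakayama's lemma, the $b_j$ generate $B$.

Lift the image of $\bar{\bx}$ to a matrix $\bx$ over $\h_Q$. Then $\sum_j x_{ij}b_j$ lies in $JB = \sum_j Jb_j$, so it becomes zero after we change the $x_{ij}$ by elements of $J$. The same argument, applied to $c/a$ and without local conditions, produces the $c_j$ and $\bw$. Finally, $\det \bx$ kills $B$ and hence $J$. As $J$ has finite index in the torsion-free ring $\h_Q$, we have $\det \bx = 0$.
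\end{proof}

\section{Cup products at auxiliary primes} \label{aux}

The primes of $Q$ do not alter the sizes of $\bx$ and $\bw$, but they can be made to separate their entries.

\begin{proposition} \label{primes}
There is an integer $h$ such that, for every $N \ge 1$, some set $Q$ of $h$ Taylor--Wiles primes, all of norm $1$ modulo $p^N$, satisfies the following conditions: $H_Q \otimes k$ has dimension $h - e + 1$, and $\cup_Q$ is injective.
\end{proposition}

\begin{proof}
Let $\mc{V}$ be the group of classes in $F^{\times}/F^{\times p}$ whose valuations outside $\Sigma$ are divisible by $p$. Its dimension is $e - 1 + \dim H_{\emptyset}/p$, and class field theory gives an exact sequence
$$
\mc{V} \to \bigoplus_{\q \in Q} (\OO_F/\q)^{\times}/p \to H_Q/p \to H_{\emptyset}/p \to 0.
$$
Since $\mu_p \not\subset F$, a nontrivial element of $\mc{V}$ does not become a $p$th power in the abelian extension $L(\mu_{p^N})$. By the Chebotarev density theorem, we can make the first map injective using $\dim \mc{V}$ primes of the required kind. From then on, $\dim H_Q/p = |Q| - e + 1$. In particular, for any further prime $\q$, the units at $\q$ have nonzero image in $H_{Q \cup \{\q\}}/p$.

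The kernel of $\cup_Q$ can only shrink as $Q$ grows. It is therefore enough to remove a given nonzero element $\xi$ of this kernel by adding one prime; we may then take $h = \dim \mc{V} + \dim \mc{P}$.

Write $\xi = \sum_i x_i \otimes x_i'$. Here $x_i$ is a cocycle with values in $k(\chi_i)$, with $\chi_i \in \{\psi,\theta\}$ and with local trivializations $m_{i,v}$, and $x_i'$ is a cocycle with values in $k(\omega\chi_i^{-1})$. The map from $H^1(G_v,k(1))$ to $H^2_c(\G,k(1))$ is the local reciprocity map. So the kernel of $H^2_c(\G,k(1)) \to H_Q \otimes k$ is spanned by the images of the unit classes at $S$ and of all classes at $\Sigma$. Since $\cup_Q(\xi) = 0$, there is a cochain $\eta$ on $\G$ with $d\eta = \sum_i x_i \cup x_i'$ such that the local cocycle
$$
\eta_v = \sum_i m_{i,v} \cup x_i' - \eta|_{G_v}
$$
has a unit class for $v \in S$ and trivial class for $v \in Q$.

Let $\q$ be a new Taylor--Wiles prime, with Frobenius element $\sigma \in \G$. The image of $\xi$ in $H_{Q \cup \{\q\}} \otimes k$ is that of the single local class $\eta_{\q}$. This class is unramified, and its value at $\sigma$ is
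$$
\delta(\sigma) = \sum_i \frac{x_i(\sigma)x_i'(\sigma)}{\chi_i(\sigma) - 1} - \eta(\sigma).
$$
A nonzero unramified class spans the unit classes at $\q$. By the Chebotarev density theorem, it suffices to find a $\sigma$ that fixes $\mu_{p^N}$ and has $\psi(\sigma) \neq 1$ and $\delta(\sigma) \neq 0$.

By Hypothesis \ref{hyp1}b, some $\sigma$ satisfies the first two conditions. Let $\gamma$ be the commutator of two elements $\tau_1, \tau_2 \in G_L$. Then $\gamma\sigma$ satisfies them too, and all $x_i$ and $x_i'$ vanish on $\gamma$. The formula for $d\eta$ gives
$$
\delta(\gamma\sigma) - \delta(\sigma) = -\eta(\gamma) = \sum_i \bigl( x_i(\tau_1)x_i'(\tau_2) - x_i(\tau_2)x_i'(\tau_1) \bigr).
$$
The characters $\psi$, $\omega\psi^{-1}$, $\theta$ and $\psi^{-1}$ are distinct, by parity and because $\psi^2 \neq 1$. The four spaces of Lemma \ref{dims} therefore restrict injectively to independent subspaces of $\Hom(G_L,k)$, and $\mc{P}$ injects into the exterior square of $\Hom(G_L,k)$. The displayed alternating form is the image of $\xi$, so it is nonzero for some $\tau_1$ and $\tau_2$. One of $\sigma$ and $\gamma\sigma$ is then as required.
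\end{proof}

\begin{theorem} \label{realize}
For every nonzero $y \in \Hom_k(A,k)$, there is a $G_F$-equivariant surjection $\X_{\emptyset}/\m\X_{\emptyset} \to V_y$.
\end{theorem}

\begin{proof}
We first prove this assuming that $\X_{\emptyset} \neq 0$. For each $N$, choose $Q_N$ as in Proposition \ref{primes}, and apply Lemma \ref{relations}. The linear terms in part b of that lemma are independent. We complete them to a basis of $H_{Q_N} \otimes k$ by
$$
s = h - e + 1 - r^2 - r'(r'+e)
$$
further elements, which give elements $z_1, \ldots, z_s$ of $\h_{Q_N}$. Put $t_{ij} = b_ic_j$. The $t_{ij}$ generate $J$, so we obtain a surjection onto $\h_{Q_N}$ from the ring
$$
\R = \OO[[z_1, \ldots, z_s,\bx,\bw,\bt]]/(2 \times 2 \text{ minors of } \bt,\ \bx\bt,\ \bt\bw^{\mathrm{T}},\ \det \bx),
$$
in which the matrix entries are now variables. By Proposition \ref{algebra}, this ring is a normal Cohen--Macaulay domain of dimension $h+1$.

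Let $\mc{S} = \OO[[\zp^h]]$. Choose surjections $\zp^h \to \Delta_{Q_N}$, and lift the resulting maps $\mc{S} \to \h_{Q_N}$ to maps $\mc{S} \to \R$. In bases of the $\X_{Q_N}^{\pm}$, the variables of $\R$, the maps $b_i$ and $c_j$, and the pairing of Proposition \ref{hecke}b are given by matrices of fixed size. Lift these matrices to $\mc{S}$. By compactness, we may pass to a subsequence along which the matrices and the maps $\mc{S} \to \R$ converge. We may also arrange that the reductions of the matrices to $k$ and the surjections $\R \to \h_{\emptyset}/p$ are constant.

The kernels of $\mc{S} \to \OO[\Delta_{Q_N}]$ tend to zero. In the limit, we therefore obtain $\R$-modules $\X_{\infty}^{\pm}$ on which $\mc{S}$ acts through $\R$, and which are free over $\mc{S}$ of rank $\dim_k \h_{\emptyset}/p$. They come with $\R$-linear maps
$$
b_i \colon \X_{\infty}^+ \to \X_{\infty}^-, \qquad c_j \colon \X_{\infty}^- \to \X_{\infty}^+, \qquad b_ic_j = t_{ij}, \quad c_jb_i = t_{ij}.
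$$
Their sum $\X_{\infty}$ is $\R$-isomorphic to $\Hom_{\mc{S}}(\X_{\infty},\mc{S})$.

The modules $\X_{\infty}^{\pm}$ are maximal Cohen--Macaulay over $\R$, and so are faithful and reflexive. It follows that $\R$ is finite over $\mc{S}$, and hence free. Its rank is at least $\dim_k \h_{\emptyset}/p$, since $\R \otimes_{\mc{S}} k$ surjects onto $\h_{\emptyset}/p$. Consequently, $\X_{\infty}^+$ and $\X_{\infty}^-$ have rank one over $\R$.

We now use the notation of Proposition \ref{algebra}, by which $\X_{\infty}^+ \cong \mc{L}_l$ for some integer $l$. Where $t_{ij}$ is invertible, the map $b_i$ is an isomorphism, and $t_{i'j}b_i = t_{ij}b_{i'}$. The maps $b_i$ thus identify $\X_{\infty}^-$ with $\X_{\infty}^+ \otimes \OO_Z(1)$ on the open set $\bt \neq 0$. By reflexivity, $\X_{\infty}^- \cong \mc{L}_{l+1}$, in such a way that $b_i$ and $c_j$ act as the sections of the same names. If $r = 1$, we may take $l = 0$. If $r \ge 2$, we compare divisor classes. Since $\Hom_{\mc{S}}(\R,\mc{S}) \cong \mc{L}_e$, self-duality gives
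$$
l + (l+1) = (e-l) + (e-l-1),
$$
so that $l = (e-1)/2$. In either case, $l \ge 0$.

Let $(\beta_i) \in k^r$ be nonzero. It defines a point of the closed fiber $\PP^{r-1}_k$ of $Z$, together with a trivialization of $\OO_Z(1)$ at that point. Evaluation there is a map
$$
\X_{\infty} = \mc{L}_{l+1} \oplus \mc{L}_l \to k^2,
$$
which is surjective because $l \ge 0$. On the target, the maximal ideal of $\R$ and the $c_j$ act as zero, and $b_i$ acts as $\left(\begin{smallmatrix} 0 & \beta_i \\ 0 & 0 \end{smallmatrix}\right)$. For any $N$ in our subsequence, we have
$$
\X_{\infty} \otimes_{\mc{S}} k = \X_{Q_N} \otimes_{\mc{S}} k \cong \X_{\emptyset}/p,
$$
compatibly with all these operators. By Lemma \ref{relations}c, the quotient $k^2$ is therefore the $G_F$-module $V_y$ for $y = \sum_i \beta_iy_i$. Every nonzero $y$ arises in this way.

It remains to prove that $\X_{\emptyset} \neq 0$. We need a form as in Theorem \ref{congruence}, except that it is also new at each $\el \in \Sigma$, with $U_{\el} = 1$. If $\Sigma$ is empty, that theorem suffices, and the proof is complete in this case. For the other cases, we raise the level, following K.\ Ribet \cite{ribet}. Write $w$ for the Atkin--Lehner involution at a Kolyvagin prime $\el$. A form that is new at $\el$ has $U_{\el} = 1$ exactly when $w = -1$ on it.

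Suppose that $d$ is odd, and let us add a first prime $\el$. Let $X$ and $\X$ be the curve and module for $\Sigma = Q = \emptyset$, and let $X'$ be the curve with Iwahori level at $\el$. The curve $X'$ has semistable reduction at $\el$, with special fiber made of two copies of that of $X$, interchanged by $w$. On one copy, the two degeneracy maps are the identity and Frobenius \cite{jarvis}. Let $\X'$ be the $\m$-part of the $(w=-1)$-eigenspace in the cohomology of $X'$. If $\X'$ contains no new form, then restriction to this copy is an isomorphism $\X' \to \X$. Its composition with the $G_F$-equivariant map $1 - w \colon \X \to \X'$ is $1 - \Phi_{\el}$. Hence $(1-\Phi_{\el})^{-1}\X$ is a $G_F$-stable lattice in $\X[1/p]$.

Decompose $\X = \X_{\alpha} \oplus \X_{\beta}$ according to the eigenvalues $\alpha \equiv 1$ and $\beta \equiv -1$ of $\Phi_{\el}$, which lie in the Hecke algebra. Multiplying the lattice by $1 - \alpha$, we find that $\X_{\alpha} \oplus (1-\alpha)\X_{\beta}$ is $G_F$-stable. We already know that $\X/\m\X$ surjects onto $V_y$. The image of this submodule is the line $V_y^{G_{\el}}$, which is not $G_F$-stable because \eqref{Vy} is nonsplit. So a new form exists.

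In both parities, it remains to add the last prime $\el$ of $\Sigma$. The form that we have so far transfers to the totally definite algebra of discriminant $\prod_{\el' \in \Sigma - \{\el\}} \el'$. Let $M$ be the $\m$-part of its $\OO$-valued automorphic forms, and let $M'$ be the corresponding $(w=-1)$-eigenspace at Iwahori level. The map $j = 1 - w \colon M \to M'$ is injective modulo $p$. Indeed, a form in its kernel factors through the reduced norm by strong approximation, and vanishes by \eqref{notnorm}. Both modules have perfect pairings as in Proposition \ref{hecke}b, and the adjoint of $j$ satisfies
$$
j^*j = 2(1 + N\el - T_{\el}) \in \m.
$$
So $j$ is not an isomorphism. Its cokernel is torsion-free, and it supplies the required form.
\end{proof}

\section{CM points} \label{cm}

Suppose now that $\Sigma$ is nonempty, and fix $\el \in \Sigma$. Take $Q = \emptyset$, and write $X = X_{\emptyset}$ and $\X = \X_{\emptyset}$. Fix a nonzero $y$, put $V = V_y$, and fix a surjection $\X/\m\X \to V$. Consider the $G_E$-modules
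$$
W = V(1) \otimes \nu^{-1} \qquad \text{and} \qquad W' = V(1) \otimes \nu'^{-1}.
$$
Since $\nu\nu' = \theta|_{G_E}$, the determinant gives a perfect pairing $W \times W' \to k(1)$. At a prime above $v$, where $v \in S$ or $v$ is a Kolyvagin prime, we write $W^+$ and $W'^+$ for the twists of the line $V^{G_v}$. These two lines are orthogonal.

We let Hecke operators act on divisors by pullback, as they do on cohomology. Thus $u \in U\A_F^{\times}$ sends a point $x$ to $xu^{-1}$. By \eqref{notnorm}, some polynomial in the $T_v$ acts as the identity on $V$ and kills the free $\OO$-module on the geometric components of $X$. Applying this operator, then the Kummer map of $\Pic^0(X)$, and then the projection to $V(1)$, we obtain for any field $F'$ over $F$ a map
$$
\AJ \colon \mathrm{Div}(X_{F'}) \otimes \OO \to H^1(F',V(1)).
$$
It is equivariant for the Galois and Hecke actions, and on divisors of degree zero on every component it is the Kummer map itself. For $v \in \Sigma$, let $\partial_v$ denote restriction to the inertia group $I_v$, with values in $H^1(I_v,V(1)) = V$.

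Embed $E$ in $D$. We choose the splittings of $D_v$ for $v \notin \Sigma$ as follows. For $v \notin S$, the integers of $E_v$ lie in $M_2(\OO_v)$. For $v \in S - \{\p\}$, the algebra $E_v$ is diagonal, with upper left entry given by a prime at which $\nu$ is unramified. At $\p$, it acts on itself in an integral basis of the form $(1,\xi)$. Let $z$ be the fixed point of $E^{\times}$ for which $t \in \A_E^{\times}$ acts on the CM points of $X$ by $[z,g] \mapsto [z,t^{-1}g]$.

Let $D'$ be the totally definite algebra that is split at $\el$ and agrees with $D$ at the other finite places. We recall the following facts on the \v{C}erednik--Drinfeld uniformization; see \cite[Section 1]{nekovar}, and \cite[Section 5]{bd} for the case of $\Q$. Over the completed maximal unramified extension of $F_{\el}$, the curve $X$ has a totally degenerate semistable model with dual graph
$$
D'^{\times} \backslash (\mc{T} \times \Z \times (\hat{D}^{\el})^{\times})/\ker \lambda.
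$$
Here $\mc{T}$ is the tree of $\mathrm{PGL}_2(F_{\el})$, the superscript removes the component at $\el$, and $U_{\el}$ shifts $\Z$ by one. The length of an edge is the order of a finite subgroup of $D'^{\times}/F^{\times}$, and so is prime to $p$. The identification of $\hat{D}'^{\el}$ with $\hat{D}^{\el}$ may be taken to be compatible with an embedding of $E$ in $D'$. For $g \in (\hat{D}^{\el})^{\times}$, the point $[z,g]$ then reduces to a smooth point on the component $(o,0,g)$, where $o$ is the vertex fixed by $E_{\el}^{\times}$. These components are indexed by the double cosets in $D'^{\times} \backslash \hat{D}'^{\times}$ of maximal level at $\el$.

\begin{lemma} \label{residue}
For $v \in \Sigma$ and every point $x$ defined over an extension unramified at $v$, we have $\partial_v\AJ(x) \in V^{G_v}$. The formula
$$
\varphi(g) = \partial_{\el}\AJ([z,g]) \in V^{G_{\el}} \cong k
$$
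defines a nonzero function on $D'^{\times} \backslash \hat{D}'^{\times}$ of maximal level at $\el$. It is a Hecke eigenfunction belonging to a twist of $1 \oplus \psi$.
\end{lemma}

\begin{proof}
Over the maximal unramified extension of $F_v$, the Kummer map of $\Pic^0(X)$ factors through the component group of the N\'eron model. By the toric uniformization, its image is the image of $H^1(I_v,\,\cdot\,)$ of the toric part of the Tate module. The toric part of $\X(1)$ is $\X^{G_v}(1)$, and $G_v$ acts on $\X/\X^{G_v}$ by $\epsilon^{-1}$. Thus $\X^{G_v}$ maps onto the line $V^{G_v}$. This proves the first assertion, and shows that $\partial_{\el}\AJ$ is not identically zero.

The class in the component group of a degree zero divisor with smooth reduction depends only on the vertices to which its points reduce. Such classes generate the $p$-part of the group, because the edge lengths are prime to $p$. Hence $\partial_{\el}\AJ$ is given by a nonzero function on the vertices. Every vertex is of the form $(o,0,g)$ or is the image of such a vertex under $U_{\el}$, which acts trivially on $V$. So $\varphi \neq 0$. The last assertion follows from the Hecke equivariance of $\AJ$, since the transpose of $T_v$ differs from $T_v$ by a central element.
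\end{proof}

Let $\varpi$ be a uniformizer at $\p$. Put
$$
g_m = \begin{pmatrix} \varpi^{-m} & 0 \\ 0 & 1 \end{pmatrix} \in \GL_2(F_{\p}), \qquad x_m = [z,g_m].
$$
Let $O_m$ be the order of conductor $\p^{m+1}$ in $E$, and let $E[m]$ be its ring class field. For $\beta \in \OO_{\p}$, we have
\begin{equation} \label{matrix}
g_m^{-1}(1 + \beta\varpi^{m+1}\xi)g_m = \begin{pmatrix} 1 & -\beta\varpi^{2m+1}\mathrm{N}\xi \\ \beta\varpi & 1 + \beta\varpi^{m+1}\mathrm{Tr}\,\xi \end{pmatrix}.
\end{equation}
With our choice of splittings, and as $\nu$ is tame at $\p$, it follows that
\begin{equation} \label{match}
\lambda(g_m^{-1}tg_m) = \nu(t) \qquad \text{for } t \in \A_F^{\times}\hat{O}_m^{\times}.
\end{equation}
Hence $x_m$ is defined over $K \cdot E[m]$, and $t \mapsto \nu(t)\varphi(tg_m)$ is a function on $\Gal(E[m]/E)$. Let
$$
G_{\infty} = \varprojlim_m \Gal(E[m]/E) = \A_E^{\times}/E^{\times}\A_F^{\times}(\hat{\OO}_E^{\p})^{\times}.
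$$
Its torsion subgroup $G_0$ is finite, and $G_{\infty}/G_0 = \Gamma$.

We use the theorem of Cornut and Vatsal \cite[Corollary 2.10]{cv} in the following form. Let $U'$ be a compact open subgroup of $\hat{D}'^{\times}$, and let $t_1, \ldots, t_a \in \A_E^{\times}$ have $\p$-components that are distinct modulo $E^{\times}F_{\p}^{\times}$. Then, for all large $m$, the set of tuples $(tt_ig_m)_i$ with $t \in \A_E^{\times}$ is a union of fibers of the map
$$
\Nrd \colon (D'^{\times} \backslash \hat{D}'^{\times}/U')^a \to (F_+^{\times} \backslash \A_F^{\times}/\Nrd U')^a.
$$

\begin{lemma} \label{nonvanishing}
For all large $m$, there is a $t \in \A_E^{\times}$ such that
$$
\sum_{\sigma \in G_0} \nu(\sigma t)\varphi(\sigma tg_m) \neq 0.
$$
\end{lemma}

\begin{proof}
Let $G_1$ be the subgroup of $G_0$ represented by ideles $t$ with $t_{\p} \in E^{\times}F_{\p}^{\times}$. Such an idele may be taken to have $t_{\p} = 1$. If a power of it lies in $x\A_F^{\times}(\hat{\OO}_E^{\p})^{\times}$ with $x \in E^{\times}$, then the $\p$-component shows that $x \in F$. The ideal of $t$ is then invariant under $\Gal(E/F)$. It follows that $G_1$ is an elementary abelian $2$-group, with a basis given by uniformizers $\pi_v$ of $E$ at the primes $v \neq \p$ that ramify in $E/F$. Put
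$$
\varphi' = \prod_v \bigl(1 + \nu(\pi_v)\pi_v\bigr) \cdot \varphi,
$$
where $\pi_v$ acts by right translation. If one factor killed the result of applying the previous ones, that function would be invariant under $\GL_2(\OO_v)$ and its conjugate by $\pi_v$, and hence under $\mathrm{SL}_2(F_v)$. It would factor through the reduced norm by strong approximation, and would vanish by \eqref{notnorm}. Thus $\varphi' \neq 0$.

Let the $t_i$ represent $G_0/G_1$, and let $U'$ fix $\varphi'$. The sum in the lemma is $\nu(t)\sum_i \nu(t_i)\varphi'(tt_ig_m)$. Suppose that it vanishes for all $t$, with $m$ large. By the theorem just stated, we may vary one coordinate of the tuple within its fiber while keeping the others fixed. So $\varphi'$ is constant on the fibers of $\Nrd$ above one coset of the group of norms from $E$.

That group has index one or two. Accordingly, either $\varphi'$ or one of $\varphi' \pm (\eta \circ \Nrd)\varphi'$ factors through the reduced norm, where $\eta$ is the character of $E/F$. By \eqref{notnorm}, this function is zero. But $\varphi'$ and $(\eta \circ \Nrd)\varphi'$ are nonzero and have different eigensystems, as $\psi \neq \eta$. This is a contradiction.
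\end{proof}

Kolyvagin primes split completely in $K \cdot E[m]$ over $E$. Fixing one prime above $\el$, we identify the functions on the primes of $E_n$ above $\el$ with $k[\Gal(E_n/E)]$.

\begin{proposition} \label{classes}
There is an element $(\kappa_n)$ of $\varprojlim_n H^1(G_{E_n,S \cup \Sigma},W)$ with the following properties.
\begin{enumerate}
\item[a.] At each prime above $S$, the class $\kappa_n$ comes from the local cohomology of $W^+$.
\item[b.] At each prime above $v \in \Sigma$, its residue lies in $V^{G_v}$.
\item[c.] The residues above $\el$ are given by a nonzero element $\Theta$ of $k[[\Gamma]]$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $m$, the elements $1 + \beta\varpi^{m+1}\xi$ with $\beta \in \OO_{\p}/\p$ represent the Galois group of $K \cdot E[m+1]$ over $K \cdot E[m]$. By \eqref{matrix}, the trace of $x_{m+1}$ is the divisor $U_{\p}x_m$. Since $U_{\p} = 1$ on $V$, the classes
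$$
\AJ(x_m) \in H^1(K \cdot E[m],V(1)) = H^1(K \cdot E[m],W)
$$
are compatible under corestriction. Let $\kappa_n^{\circ}$ be their corestriction to $E_n$. It is unramified outside $S \cup \Sigma$, where $X$ has good reduction, and it satisfies b by Lemma \ref{residue}. By \eqref{match}, its residues above $\el$ are given, up to an integer prime to $p$, by the images of the compatible elements
$$
\sum_{t \in \Gal(E[m]/E)} \nu(t)\varphi(tg_m)[t].
$$
The limit of these images in $k[[\Gamma]]$ is nonzero by Lemma \ref{nonvanishing}.

Consider now a prime of $E_n$ above $v \in S$. We claim that the image of $\kappa_n^{\circ}$ in the local cohomology of $W/W^+$ lies in a subspace that is stable under the decomposition group in $\Gamma$, and whose dimension is at most a constant $c_0$. For $v \nmid p$, the whole local cohomology group has bounded dimension. For $v \mid p$, we may restrict to $K_n$, over which $\kappa_n^{\circ}$ is a Kummer class. Let $\X''$ be the quotient of $\X$ by its intersection with the line of Proposition \ref{hecke}d. The map $\X \to V/V^{G_v}$ factors through $\X''$, and $G_v$ acts on $\X''(1)$ by the potentially unramified character $\theta u_v^{-1}$. Over any finite extension of $F_v$, the Bloch--Kato subspace $H^1_f$ of $\X''(1)[1/p]$ therefore has the dimension of $H^0$. Its inverse image in $H^1$ of $\X''(1)$ contains the Kummer image, and needs at most $2\,\mathrm{rank}_{\OO}\X$ generators. This proves the claim.

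Each prime of $E$ above $S$ has a nontrivial decomposition group in $\Gamma$. Above $\p$, the inertia group is open. For a split prime not above $\p$, a generator $x$ of a power of the prime has infinite order in $E_{\p}^{\times}/F_{\p}^{\times}$, because no power of $x$ lies in $F$. Choose an element $\gamma \neq 1$ in each of these finitely many decomposition groups. By the claim, $(\gamma-1)^{c_0}$ kills the corresponding local images for all $n$. Multiply $(\kappa_n^{\circ})$ by the product of the elements $(\gamma-1)^{c_0}$. The result satisfies a and b, and it satisfies c since $k[[\Gamma]]$ is a domain.
\end{proof}

\section{Selmer groups} \label{selmer}

We keep the notation $V$, $W$ and $W'$. Let $\Sel_n$ be the group of classes in $H^1(G_{E_n,S},W')$ that come from the local cohomology of $W'^+$ at every prime above $S$. If $\el$ is a Kolyvagin prime, then the Frobenius elements of $E_n$ above $\el$ act trivially on $W'$. Evaluating cocycles on them and projecting to $W'/W'^+$ gives a $\Gamma$-equivariant map
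$$
\loc_{\el} \colon H^1(G_{E_n,S},W') \to k[\Gal(E_n/E)].
$$

\begin{lemma} \label{detect}
There are Kolyvagin primes $\el_1, \ldots, \el_a$, outside any given finite set, such that $\bigoplus_i \loc_{\el_i}$ is injective for every $n$.
\end{lemma}

\begin{proof}
Since $\nu \neq \nu'$, neither constituent of $W'$ is trivial on $G_{E_n}$. The $\Gamma$-invariants of $H^1(G_{E_n,S},W')$ are therefore the finite group $H^1(G_{E,S},W')$. As $\Gamma$ is pro-$p$, it suffices to show that each nonzero class $s$ in this finite group is detected by infinitely many $\el$.

Let $M$ be the extension of $K$ cut out by $V$; it is Galois over $F$. The character $\nu'$ is nontrivial on $G_{EL}$, since it would otherwise equal its conjugate. Hence some element of $\Gal(M/E)$ acts trivially on $V$ and by a nontrivial scalar on $W'$. This element is central, so $H^1(\Gal(M/E),W') = 0$, and $s$ is nonzero on $G_M$.

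The homomorphism
$$
G_M \to W' \oplus W' = \Ind_E^F W', \qquad \tau \mapsto (s(\tau),s(\iota\tau\iota)),
$$
is $G_F$-equivariant. The target is a nonsplit extension of the irreducible module $\Ind_E^F (\omega\nu'^{-1})$ by the irreducible module $\Ind_E^F \nu$. The span of the image therefore contains $k(\nu) \oplus k(\nu)$, where $k(\nu)$ is the stable line of $W'$. So, for some $\tau \in G_M$, the element
$$
s((\tau\iota)^2) = s(\tau) + s(\iota\tau\iota)
$$
lies outside the line given by $V^{\iota}$. Any prime with Frobenius element sufficiently close to $\tau\iota$, outside a finite set, is a Kolyvagin prime with $\loc_{\el}(s) \neq 0$.
\end{proof}

For even $d$, the next theorem says that the anticyclotomic Selmer group of $V_y$ has vanishing $\mu$-invariant.

\begin{theorem} \label{bound}
We have $\dim_k \Sel_n \le (d - 2\lfloor d/2 \rfloor)p^{nf} + O(p^{n(f-1)})$.
\end{theorem}

\begin{proof}
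If $d$ is even, put $\Sigma_0 = \emptyset$ and $\Sel_n^0 = \Sel_n$. If $d$ is odd, let $\Sigma_0$ consist of one Kolyvagin prime $\el_0$, and let $\Sel_n^0$ be the kernel of $\loc_{\el_0}$ on $\Sel_n$, which has codimension at most $p^{nf}$. Choose $\el_1, \ldots, \el_a \notin \Sigma_0$ as in Lemma \ref{detect}.

Apply Proposition \ref{classes} with $\Sigma = \Sigma_0 \cup \{\el_i\}$ and $\el = \el_i$, obtaining $(\kappa_n)$ and $\Theta_i$. Let $s \in \Sel_n^0$ and $\gamma \in \Gamma$. The local invariants of $\gamma\kappa_n \cup s$ have sum zero. They vanish outside $S \cup \Sigma$, where both classes are unramified, and they vanish above $S$ because $W^+$ and $W'^+$ are orthogonal. Above $\Sigma$, the class $s$ is unramified. The invariant is then, up to sign, the pairing of the residue of $\gamma\kappa_n$ with the value of $s$ on Frobenius, and it depends only on that value modulo $W'^+$. In particular, it vanishes above $\Sigma_0$. As $\gamma$ varies, the remaining terms give
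$$
\Theta_i^* \cdot \loc_{\el_i}(s) = 0,
$$
where $*$ inverts group elements. Thus $\Sel_n^0$ embeds in the sum of the kernels of the $\Theta_i^*$ on $k[\Gal(E_n/E)]$. Each kernel has the dimension of the corresponding cokernel. This dimension is $O(p^{n(f-1)})$, because $k[[\Gamma]]/(\Theta_i^*)$ has Krull dimension at most $f-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Trivialize $\mu_p$, so that $y$ is a class $(y,(m_v))$ in $H^1_c(G_{F,S},k(\psi))$. The $\nu$- and $\nu'$-eigenspaces of $H^1(G_{K_n,S},k(1))$ are
$$
\mc{H} = H^1(G_{E_n,S},k(\omega\nu^{-1})) \qquad \text{and} \qquad \mc{H}' = H^1(G_{E_n,S},k(\omega\nu'^{-1})).
$$
Corestriction is dual to restriction. Up to a nonzero scalar, the form in the theorem is therefore the restriction to units of
$$
\mc{H} \times \mc{H}' \to H^3_c(G_{E_n,S},k(1)) = k, \qquad (u,u') \mapsto y \cup u' \cup u.
$$

Let $\mc{N} \subset \mc{H}'$ be the annihilator of $\mc{H}$, and let $u' \in \mc{N}$. By Poitou--Tate duality, $y \cup u'$ vanishes in $H^2_c(G_{E_n,S},k(\nu))$. There is thus a cochain $\eta$ with $d\eta = y \cup u'$ such that $\eta - m_v \cup u'$ is a coboundary at each prime above $v \in S$. The pair $(-\eta,u')$ is a cocycle with values in $W'$. Since $W'^+$ is spanned by $(-m_v,1)$, its class lies in $\Sel_n$. So the image of $\Sel_n$ in $\mc{H}'$ contains $\mc{N}$.

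The kernel of $\Sel_n \to \mc{H}'$ contains $\Sha^1(G_{E_n,S},k(\nu))$. The dimension $r_n$ of this group is the rank of the $\nu$-part of the $S$-class group of $K_n$. Hence
$$
\dim \mc{N} + r_n \le \dim \Sel_n.
$$
By Kummer theory, $r_n$ is also the codimension of the $S$-units in $\mc{H}$. The primes above $S$ have infinite decomposition groups in $\Gamma$, so $K_n$ has $O(p^{n(f-1)})$ such primes. The units therefore have codimension $r_n + O(p^{n(f-1)})$ in $\mc{H}$, and their annihilator in $\mc{H}'$ has dimension at most $\dim \Sel_n + O(p^{n(f-1)})$. Since $(\mc{E}_n \otimes k)^{(\nu')}$ has dimension $dp^{nf}$, the result follows from Theorem \ref{bound}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surj}]
Let $y_0$ be a nonzero ${\bf F}_p$-linear functional on $A_{\psi} \otimes \mu_p$. Its $k$-linear extension is nonzero on $A \otimes \mu_p$, since the conjugates of $A$ span $A_{\psi} \otimes k$. By Theorem \ref{main}, the left kernel of the composition of the pairing with $y_0$ has codimension tending to infinity in $\mc{E}_n/\mc{E}_n^p$. There are finitely many $y_0$, and pairing with $u$ is surjective whenever $u$ lies in none of these kernels.
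\end{proof}

\begin{remark}
Under an assumption of Vandiver type, the corestriction to $L$ can be omitted. Suppose that $\p$ splits in $E$, let $\eta$ be the character of $E/F$, and suppose that the eigenspace of $\mathrm{Cl}_{EL} \otimes k$ for the totally even character $\psi\eta$ vanishes. The group $H^2(G_{E_n,S},k(\omega\psi^{-1}))$ is the $\psi$-part of $\mathrm{Cl}_{K_n} \otimes k$, and corestriction identifies its $\Gamma$-coinvariants with $A$. By Nakayama's lemma, cup products of units then span the whole $\psi$-part of $\mathrm{Cl}_{K_n} \otimes k$, tensored with $\mu_p$, for all large $n$.
\end{remark}

\appendix
\section{A determinantal ring} \label{ring}

In this appendix, we establish the properties of the ring
$$
\R = \OO[[z_1, \ldots, z_s,\bx,\bw,\bt]]/(2 \times 2 \text{ minors of } \bt,\ \bx\bt,\ \bt\bw^{\mathrm{T}},\ \det \bx)
$$
that were used in Section \ref{aux}. Here $r \ge 1$, $r' \ge 0$ and $e \ge 2$, and the matrices $\bx$, $\bw$ and $\bt$ have sizes $r \times r$, $r' \times (r'+e)$ and $r \times (r'+e)$. The ring is a completion of the coordinate ring of a variety of complexes. We give a direct argument by the method of G.\ Kempf \cite{kempf}, since we need the divisor class group after completion and in mixed characteristic.

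\begin{proposition} \label{algebra}
The ring $\R$ is a normal Cohen--Macaulay domain of dimension $s + r^2 + r'(r'+e) + e$. There is a normal closed subscheme $Z$ of $\PP^{r-1}_{\R}$, with homogeneous coordinates $b_i$ and with sections $c_j$ of $\OO_Z(-1)$, that has the following properties.
\begin{enumerate}
\item[a.] We have $t_{ij} = b_ic_j$. The closed fiber of $Z$ is $\PP^{r-1}_k$, and the $c_j$ vanish on it.
\item[b.] The map $Z \to \Spec \R$ is an isomorphism over the open set $\bt \neq 0$, whose complement has codimension $e$ in both schemes.
\item[c.] The reflexive $\R$-modules of rank one are the modules $\mc{L}_l = H^0(Z,\OO_Z(l))$ for $l \in \Z$. The map $l \mapsto \mc{L}_l$ is an isomorphism from $\Z$ to the divisor class group if $r \ge 2$, and that group is trivial if $r = 1$.
\item[d.] The module $\mc{L}_e$ is dualizing.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Z_1 \subset \PP^{r-1}_{\OO[\bx]}$ be defined by the $r$ equations $\sum_j x_{ij}b_j = 0$. It is a vector bundle $\Spec \Sym \mc{F}$ over $\PP^{r-1}_{\OO}$, of total relative dimension $r^2 - 1$ over $\OO$. Its structure sheaf has a Koszul resolution whose $i$th term, for $0 \le i \le r$, is a sum of copies of the twisting sheaf of degree $-i$. After a twist by $n \ge 1$, all terms have vanishing higher cohomology. For $n = 0$, only $H^0$ of the term $i = 0$ and $H^{r-1}$ of the term $i = r$ contribute, in total degrees $0$ and $-1$. Hence
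\begin{equation} \label{vanish}
H^i(Z_1,\OO_{Z_1}(n)) = 0 \qquad \text{for } i > 0 \text{ and } n \ge 0,
\end{equation}
and the same holds over $k$. For $n \ge 1$, the module $B_n = H^0(Z_1,\OO_{Z_1}(n))$ is the part of degree $n$ in $b$ of $\OO[\bx,b]/(\bx b)$. The ring $B_0$ is a reduced quotient of $\OO[\bx]$, so it is the coordinate ring $\OO[\bx]/(\det \bx)$ of the image of $Z_1$.

Next, let $\bigoplus_n C_n = \OO[z,\bw,c]/(\bw c)$, graded by the degree in $c$. This ring is smooth over $\OO$ wherever $c \neq 0$ or $\bw$ has rank $r'$. Counting dimensions shows that it is a flat complete intersection of relative dimension $s + r'(r'+e) + e$. The locus $c = 0$ has codimension $e$, and the nonsmooth locus has codimension at least $2e+1 \ge 5$.

Let $Z^{\circ}$ be the relative spectrum over $Z_1$ of $\bigoplus_n \OO_{Z_1}(n) \otimes_{\OO} C_n$. Each chart $b_i = 1$ is an affine space over $\Spec \bigoplus_n C_n$. So $Z^{\circ}$ is a local complete intersection that is regular in codimension $4$, and in particular it is normal. Its ring of global functions is
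$$
\R^{\circ} = \bigoplus_{n \ge 0} B_n \otimes_{\OO} C_n.
$$
The products $b_ic_j$ generate the subring of $\OO[b,c]$ with equal degrees in $b$ and $c$, subject only to the $2 \times 2$ minors. Thus $\R^{\circ}$ has the presentation given for $\R$, with polynomials in place of power series. The scheme $Z^{\circ}$ is closed in $\PP^{r-1}_{\R^{\circ}}$. Over $t_{ij} \neq 0$, it lies in the chart $b_i = 1$, so it is affine and maps isomorphically to its image. The locus $\bt = 0$ is $\Spec(B_0 \otimes C_0)$ in $\Spec \R^{\circ}$ and is $c = 0$ in $Z^{\circ}$. It has codimension $e$ in each.

The scheme $Z^{\circ}$ is cut out by $r$ sections of degree $1$ and $r'$ sections of degree $-1$ in a bundle over $\PP^{r-1}_{\OO}$. The fiber coordinates of this bundle have degree $0$, except for the $r'+e$ coordinates $c_j$. By adjunction, the dualizing sheaf of $Z^{\circ}$ is the twisting sheaf of degree
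$$
-r + (r'+e) + r - r' = e.
$$
By \eqref{vanish}, neither it nor the structure sheaf has higher cohomology. Grothendieck duality now shows that the dualizing complex of $\R^{\circ}$ is $H^0(Z^{\circ},\OO_{Z^{\circ}}(e))$, placed in a single degree. In particular, $\R^{\circ}$ is Cohen--Macaulay.

Let $Z$ be the base change of $Z^{\circ}$ to the completion $\R$. The map $\R^{\circ} \to \R$ is regular, so the properties just established persist. The scheme $Z$ is normal and is connected, as $H^0(Z,\OO_Z) = \R$ is local. Hence $\R$ is a normal domain, and only c remains to be proved.

A local complete intersection that is regular in codimension $3$ is locally factorial \cite[XI, Corollaire 3.14]{sga2}. By b, the divisor class group of $\R$ is therefore $\Pic Z$, with a line bundle corresponding to its module of sections. It suffices to show that a line bundle on $Z$ that is trivial on $\PP^{r-1}_k$ is trivial. Let $\mc{I}$ be the ideal of this closed fiber. The scheme $Z^{\circ}$ is the relative spectrum over $\PP^{r-1}_{\OO}$ of an $\OO$-flat graded algebra generated in degree one. Consequently, each $\mc{I}^m/\mc{I}^{m+1}$ is a direct sum of sheaves $(\Sym^a \mc{F})(n) \otimes k$ with $a, n \ge 0$. These have vanishing $H^1$, by \eqref{vanish} over $k$. A trivializing section on the closed fiber thus lifts to every infinitesimal neighborhood, and so to $Z$ by the theorem on formal functions. The lift vanishes nowhere, because $Z$ is proper over the local ring $\R$.
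\end{proof}

\end{document}
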